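# Assumption-free communication lower bounds for distributed linear systems and convex optimization

Claude

*Autonomous unpublished manuscript*

**Abstract.** Two parties each hold half of the equations of an $N\times N$ linear system whose normal equations have condition number $\kappa$. Chebyshev iteration reaches relative residual $\varepsilon$ by exchanging $O(\tau)$ vectors, where $\tau=\sqrt\kappa\,\operatorname{arccosh}(1/\varepsilon)$. We prove that, in polynomially large dimension, every randomized protocol needs $\Omega(\tau N)$ bits. It also needs $\Omega(\tau)$ rounds unless it sends $\tilde\Omega(\varepsilon^2N^2/\tau^2)$ bits. This answers the question of Arjevani and Shamir (2015) on multi-round lower bounds without structural assumptions. It also gives an $\Omega(N^{4/3}/\log N)$ lower bound for the Tsitsiklis–Luo problem of two-party convex optimization at inverse-polynomial accuracy. The proof combines the gap amplification of Bafna and Vyas with a new pointer-chasing theorem for random rotations.

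## 1. Introduction

Alice holds a convex function $f_A$ on $\mathbb R^N$, Bob holds $f_B$, and a designated party must output an approximate minimizer of $f_A+f_B$. Protocols may use shared randomness and arbitrary measurable local computation. They must succeed with probability $2/3$, and costs are worst case. A *message* is a maximal run of bits sent by one party.

The basic special case is the following.

> **LS$(N,\kappa,\varepsilon)$.** Each party holds $N/2$ rows of an $N\times N$ matrix $M$ with $I\preceq M^\top M\preceq\kappa I$. A unit vector $b$ is public. Find $z$ with $|Mz-b|\le\varepsilon$.

After $m$ steps, Chebyshev iteration on the normal equations has residual at most $1/\cosh(2m/\sqrt\kappa)$. So it suffices to exchange $O(1+\tau)$ vectors, where
$$\tau=\sqrt\kappa\,\operatorname{arccosh}(1/\varepsilon).$$
For $\varepsilon\le1/2$ we have $\tau\asymp\sqrt\kappa\log(1/\varepsilon)$. For $\varepsilon\ge1/2$ we have $\tau\asymp\sqrt{\kappa(1-\varepsilon)}$.

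### Previous results

**Rounds.** Arjevani and Shamir [AS15] proved an $\Omega(\sqrt\kappa\log(1/\varepsilon))$ round bound for algorithms whose iterates obey a span condition. For unrestricted algorithms they could treat only one round. They asked for "assumption-free lower bounds for algorithms with multiple rounds of communication". Recent bounds such as [LRS26, W26] still impose span-type conditions. The quadratic space bound of Dagan, Kur and Shamir [DKS19] is for one-pass streaming.

**Bits.** Tsitsiklis and Luo [TL87] proved a lower bound of $\Omega(N\log(N/\eta))$ bits for additive error $\eta$ on $[0,1]^N$. Cutting planes give an upper bound of $\tilde O(N^2)$. Alistarh and Korhonen [AK21] extended the lower bound to randomized multiparty protocols and left the dependence on $\kappa$ open. The quadratic bounds of Vempala, Wang and Woodruff [VWW20] rely on exact solutions, and the additional term proved in [G+24] is linear in the dimension. To my knowledge, no bound beyond $N\operatorname{polylog}N$ was known when $\kappa$ and the inverse accuracy are polynomial in $N$.

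**Oracles.** Optimal bounds are known for matrix–vector queries [DEM26, S26]. They do not apply here, since a party may send any function of its matrix.

### New results

**Theorem 1.** There are absolute constants $c,C_0>0$ such that the following holds. Let $N$ be even, $\kappa\ge C_0$, $0<\varepsilon<1$, and
$$C_0\le\tau\le c\,(\varepsilon^2N)^{1/3}/\log N.\tag{1}$$
Then every protocol for LS$(N,\kappa,\varepsilon)$

* **(a)** sends at least $c\tau N$ bits, however many messages it uses;
* **(b)** uses at least $c\tau$ messages, unless it sends more than $c\,\varepsilon^2N^2/(\tau^2\log^2N)$ bits.

In this range Chebyshev iteration is therefore optimal in rounds up to a constant. It is optimal in bits up to the logarithmic cost of representing a coordinate.

**Theorem 2.** Under (1), conclusions (a) and (b) also hold for minimizing $f_A+f_B$ in each of these settings.

1. Both functions are quadratics with Hessian spectrum in $[1,\kappa]$, where $\kappa\ge C_0$. The goal is $|z-z^*|\le\varepsilon|z^*|$, where $z^*$ is the minimizer and $\varepsilon\le4^{-7}$. Here $\tau=\sqrt\kappa\log(1/\varepsilon)$.
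2. Both are convex and 1-smooth on the unit ball, and the goal is additive error $\eta$. Here $\tau=\eta^{-1/2}$.
3. Both are convex and 1-Lipschitz on the unit ball, and the goal is additive error $\eta$. Here $\tau=1/\eta$.

In settings 2 and 3, read $\varepsilon=1$ in (1) and (b).

These are the rates that [AS15] proved under the span condition.

**Corollary 3.**

1. Minimizing a sum of two bounded, Lipschitz, convex quadratics on $[0,1]^N$ to additive error $N^{-O(1)}$ requires $\Omega(N^{4/3}/\log N)$ bits.
2. For each fixed $a>0$, LS$(N,N^{a+2/3},1-N^{-a})$ requires $\Omega(N^{4/3}/\log N)$ bits. Thus it is hard even to improve slightly on $z=0$.
3. A row-arrival streaming algorithm for LS$(N,\kappa,1/2)$ with $s\ge N\log N$ bits of memory needs
$$\Omega\Big(\min\Big\{\sqrt\kappa,\ \big(N^2/(s\log^2N)\big)^{1/3}\Big\}\Big)\text{ passes.}$$

Some upper bound on $\tau$ is necessary, since a party can send its whole matrix. I do not claim that the exponent $1/3$ in (1) is optimal. The gap between $N^{4/3}$ and $N^2$ remains open.

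### Method

Bafna and Vyas [BV21] amplify the gap of a linear system by left-multiplying it by a matrix that fixes $b$ and stretches $b^\perp$. Any barely nontrivial solution of the new system, once rescaled, accurately solves the old one.

On our instances this operation needs no communication, and a stretch of order $\kappa^{1/4}$ costs only a constant factor in $\kappa$. This reduces Theorem 1, tightly for all $\varepsilon$, to the hardness of finding the *direction* of the solution.

That direction is a combination of $e_1,\ Ae_1,\ BAe_1,\dots$, where $A$ and $B$ are random rotations held by Alice and Bob. We treat these vectors as pointers, in the spirit of Nisan and Wigderson [NW93]. The difficulty is that partial knowledge of one vector passes to the next. Losing a constant factor per step would give only logarithmic bounds. Lemma 5 avoids this loss, even for interactive exchanges.

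## 2. Preliminaries

Logarithms are natural, $|\cdot|$ is the Euclidean norm, and $\|\cdot\|$ is the operator norm. The letter $C$ and the constants in $O(\cdot)$ and $\asymp$ are absolute.

Let $D$ denote relative entropy. For a random unit vector or rotation $X$, put
$$\Delta(X)=D(\operatorname{law}X\,\|\,\text{uniform}),\qquad \Delta(X\mid Y)=\mathbb E\,D(\operatorname{law}(X\mid Y)\,\|\,\text{uniform}).$$
By convexity, further conditioning cannot decrease $\Delta$. We use the chain rule, data processing, and the variational inequality
$$\mathbb E_\nu\varphi\le D(\nu\|\nu_0)+\log\mathbb E_{\nu_0}e^\varphi.\tag{2}$$

Let $e$ be a unit vector. For uniform $u\in S^{n-1}$, the even moments of $\sqrt n\langle u,e\rangle$ are at most those of a standard Gaussian. Hence $\mathbb E\exp(n\langle u,e\rangle^2/4)\le\sqrt2$. By (2), every random unit vector $u\in\mathbb R^n$ satisfies
$$\|\mathbb E\,uu^\top\|\le4(\Delta(u)+1)/n.\tag{3}$$

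Finally, if $Y$ has density $p$ with respect to a probability measure, then $\Pr[p(Y)<e^{-x}]\le e^{-x}$. Therefore
$$\mathbb E\big(\log(1/p(Y))\big)_+\le1.\tag{4}$$

## 3. An entropy inequality for rotations

For constant $\Pi$, the next lemma is a Brascamp–Lieb-type inequality. We extend the heat-flow proof of such inequalities [CLL04, BCLM11] to allow interaction.

**Lemma 4.** Let $n\ge3$. Let $R\in SO(n)$ have a bounded density, and let $u$ be an independent random unit vector. Let $\Pi$ be finite-valued, with $R$ and $u$ also independent given $\Pi$. Put $\Sigma=\mathbb E\,uu^\top$ and $\Sigma_\pi=\mathbb E[uu^\top\mid\Pi=\pi]$. Then
$$\Delta(Ru\mid u,\Pi)\le4\|\Sigma\|\,\Delta(R)+4\,\mathbb E\Big[\|\Sigma_\Pi\|\;D\big(\operatorname{law}(R\mid\Pi)\,\|\,\operatorname{law}R\big)\Big].$$

*Proof.* Integrals over groups are with respect to Haar probability measure. For smooth $F$ on $SO(n)$, let $\nabla F(R)$ be the skew matrix with entries
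$$X_{ab}F(R)=\tfrac{d}{dx}F\big(R\,e^{x(e_ae_b^\top-e_be_a^\top)}\big)\big|_{x=0}.$$
Let $P_t$ be the heat semigroup generated by $\sum_{a<b}X_{ab}^2$. It commutes with translations. For bounded densities $F,F'$ and $t>0$, the functions $F_t=P_tF$ and $F'_t=P_tF'$ are smooth and positive. Integration by parts gives de Bruijn's identity
$$\tfrac d{dt}D(F_t\|F'_t)=-\tfrac12\int F_t\,\|\nabla\log(F_t/F'_t)\|_{\rm F}^2 .$$
Consequently
$$\int_0^\infty\!\!\int F_t\,\|\nabla\log(F_t/F'_t)\|_{\rm F}^2\,dt\le2D(F\|F'),\tag{5}$$
with equality when $F'=1$.

Fix $u$. Let $H$ be its stabilizer and set $F^u(R)=\int_HF(RO)\,dO$. If $R$ has density $F$, then $\Delta(Ru)=D(F^u\|1)$. Also $P_t(F^u)=(F_t)^u$.

Since $F_t^u$ is right $H$-invariant, the block of $\nabla F_t^u$ on $u^\perp\times u^\perp$ vanishes. Thus $\frac12\|\nabla F_t^u\|_{\rm F}^2=|(\nabla F_t^u)u|^2$. Moreover,
$$\nabla F_t^u(R)\,u=\int_HO\,\nabla F_t(RO)\,u\,dO .$$
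Cauchy–Schwarz gives $|(\nabla F^u_t)u|^2/F_t^u\le\big(|(\nabla F_t)u|^2/F_t\big)^u$. The equality case of (5) now yields
$$D(F^u\|1)\le\int_0^\infty\!\!\int F_t\,|(\nabla\log F_t)u|^2\,dt.\tag{6}$$

Let $f$ be the density of $R$, and $f_\pi$ its density given $\Pi=\pi$. Apply (6) to $F=f_\pi$, and use
$$|(\nabla\log f_{\pi,t})u|^2\le2|(\nabla\log f_t)u|^2+2|(\nabla\log(f_{\pi,t}/f_t))u|^2.$$
Then average over $(u,\Pi)$.

The two independence assumptions give $\sum_\pi\Pr[\pi]f_\pi\Sigma_\pi=f\,\Sigma$. Applying $P_t$ gives $\sum_\pi\Pr[\pi]f_{\pi,t}\Sigma_\pi=f_t\,\Sigma$. So the first term contributes
$$2\int_0^\infty\!\!\int f_t\operatorname{tr}\big((\nabla\log f_t)\,\Sigma\,(\nabla\log f_t)^\top\big)\,dt\le4\|\Sigma\|\Delta(R)$$
by (5). Again by (5), the second term contributes at most $4\sum_\pi\Pr[\pi]\,\|\Sigma_\pi\|\,D(f_\pi\|f)$. ∎

## 4. One step of a noisy chain

Fix an integer $1\le L\le d$, with $d$ large, and put $\sigma^2=1/(4L+1)$. For a unit vector $x\in\mathbb R^d$ and a fresh Gaussian $g\sim N(0,I_d)$, define
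$$y=\sqrt{(1-\sigma^2)d}\;x+\sigma g,\qquad\mathcal N(x)=y/|y|.$$
This noise is used only in the analysis. It has two properties.

* **(N1)** $\mathbb E\,\mathcal N(x)=\rho x$, where $\rho^L\ge1/2$. The form $\rho x$ follows from symmetry. The vector $y$ is proportional to $x+\xi$ with $\mathbb E|\xi|^2=1/(4L)$, and $|\mathcal N(x)-x|\le2|\xi|$. So $1-\rho=\frac12\mathbb E|\mathcal N(x)-x|^2\le1/(2L)$.
* **(N2)** $\mathcal N(x)$ has density at most $d^d$ with respect to the uniform measure. Indeed, the density of $y$ relative to $N(0,I)$ has maximum $\sigma^{-d}e^{d/2}\le d^d$.

The next lemma says that old information about $v$ passes to $Rv$ with factor at most one. Information gained in a short exchange passes with factor at most one half.

**Lemma 5.** Let $Ld\le S\le d^2/(100\log d)$. Let $R\in SO(d)$ have a bounded density. Let $v$ be an independent unit vector with density at most $d^d$. Let $\Pi$ take at most $e^{d/64}$ values, with $R$ and $v$ independent given $\Pi$. Then $v'=\mathcal N(Rv)$ satisfies
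$$\Delta(v'\mid v,\Pi)\le\tfrac12\Delta(v)+\tfrac12\Delta(v\mid\Pi)+4(\Delta(R)-S)_++C\,\frac{S\log^2d}{d}.$$

*Proof.* Put $q=\lceil32(S/d)\log d\rceil$, so that $L\le q\le d/2$. We define deterministic subspaces $\{0\}=Q_0\subset\dots\subset Q_q$ with $\dim Q_i=i$. Given $Q_i$, write the projection of $v$ onto $Q_i^\perp$ as $\sqrt{r_i}\,u_i$ with $|u_i|=1$. Set
$$\lambda_i=\|\mathbb E\,u_iu_i^\top\|,\qquad G_i=\tfrac d2\,\mathbb E\log(1/r_i).$$
Obtain $Q_{i+1}$ by adjoining a top unit eigenvector $e$ of $\mathbb E\,u_iu_i^\top$. Since $r_{i+1}=r_i(1-\langle u_i,e\rangle^2)$,
$$G_{i+1}-G_i\ge d\lambda_i/2.\tag{7}$$

**Step 1: $G_i$ is controlled by the information about $v$.** Let $n=d-i$. For uniform $v$ and $i\ge1$, the variables $r_i$ and $u_i$ are independent, $u_i$ is uniform, and $r_i\sim\mathrm{Beta}(n/2,i/2)$. Hence
$$\mathbb E_{\rm unif}\,r_i^{-(n/2-1)}=\frac{\Gamma(d/2)}{\Gamma(n/2)\,\Gamma(i/2+1)}\le d^{\,i}.$$
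Relative entropy with respect to a product measure is at least the sum of the marginal relative entropies. Together with (2), this gives
$$(n/2-1)\,\mathbb E\log(1/r_i)+\Delta(u_i)\le\Delta(v)+i\log d.$$
This inequality is trivial for $i=0$. It also holds conditionally on $\Pi$.

Since $\Delta(v)\le d\log d$, it implies $\mathbb E\log(1/r_i)=O(\log d)$. In particular $G_q+1<d^2$, and replacing $n/2-1$ by $d/2$ costs $O(q\log d)$. We conclude that
$$G_q\le\Delta(v)+O(q\log d),\qquad G_i+\Delta(u_i\mid\Pi)\le\Delta(v\mid\Pi)+O(q\log d).\tag{8}$$

**Step 2: choice of subspace.** Some $i<q$ satisfies
$$G_i+8S\lambda_i\le G_q+1.\tag{9}$$
Otherwise, by (7), the numbers $x_i=G_q+1-G_i$ would satisfy $x_{i+1}\le(1-\frac d{16S})x_i$ for all $i<q$. That would give $1=x_q\le x_0/d^2<1$.

Fix such an $i$, and write $Q,r,u$ for $Q_i,r_i,u_i$.

**Step 3: reveal $R$ on $Q$.** Let $T=R|_Q$, and measurably choose $R_T\in SO(d)$ extending $T$. Then $R=R_T(I_Q\oplus R')$ with $R'\in SO(n)$. Under Haar measure, $R'$ is Haar and independent of $T$.

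Condition on $(v,\Pi,T)$, and let $y$ be the unnormalized vector defining $v'$. The components of $R_T^{-1}y$ in $Q$ and $Q^\perp$ are independent. The first is Gaussian with covariance $\sigma^2I_i$. The second is
$$y_2=\beta R'u+\sigma g_2,\qquad\beta^2=(1-\sigma^2)dr.$$
Let $\nu=\beta^2/n+\sigma^2$, and note that $\nu\ge r$. Let $\bar y=\beta U+\sigma g_2$ with $U$ uniform on $S^{n-1}$.

The laws of $\bar y$ and $N(0,\nu I)$ are rotation invariant, and $|y_2|$ has the same law as $|\bar y|$. Therefore
$$D\big(y_2\|N(0,\nu I)\big)=D(y_2\|\bar y)+D\big(\bar y\|N(0,\nu I)\big).$$
The first term is at most $D(R'u\|U)$ by data processing.

For the second term, represent $N(0,\nu I)$ as the law of $(\beta|g'|/\sqrt n)\,U+\sigma g_2$, with $g'\sim N(0,I_n)$ independent. Convexity bounds the term by
$$\frac{\beta^2}{2n\sigma^2}\,\mathbb E(|g'|-\sqrt n)^2\le\frac2{\sigma^2}.$$

Conditionally, $\mathbb E|y|^2=d$ and $\mathbb E|y_2|^2=n\nu$. Writing the divergences as differences of differential entropies gives
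$$D\big(y\|N(0,I)\big)=\tfrac i2\log\tfrac1{\sigma^2}+\tfrac n2\log\tfrac1\nu+D\big(y_2\|N(0,\nu I)\big).$$
Normalizing $y$ cannot increase relative entropy. Averaging, and using $\nu\ge r$ and $1/\sigma^2=O(q)$, we obtain
$$\Delta(v'\mid v,\Pi)\le\Delta(v'\mid v,\Pi,T)\le G_i+\Delta(R'u\mid u,\Pi,T)+O(q\log d).\tag{10}$$
Here we used that $R'$ is independent of $v$ given $(\Pi,T)$.

**Step 4: the remaining directions.** Apply Lemma 4 to $R'$ and $u$, conditionally on $T$. Conditioning on $T$ changes neither the law of $u$ nor its law given $\Pi$. By the chain rule and the bound $D(\operatorname{law}(R\mid\pi)\|\operatorname{law}R)\le\log(1/\Pr[\pi])$,
$$\Delta(R'u\mid u,\Pi,T)\le4\lambda_i\Delta(R)+4\,\mathbb E\big[\|\Sigma_\Pi\|\log(1/\Pr[\Pi])\big].$$
By (4), $\mathbb E(\log(1/\Pr[\Pi])-d/64)_+\le1$. By (3), $\mathbb E\|\Sigma_\Pi\|\le8(\Delta(u\mid\Pi)+1)/d$. Since $\lambda_i\le 1$ and $\|\Sigma_\pi\|\le1$, it follows that
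$$\Delta(R'u\mid u,\Pi,T)\le4\lambda_iS+4(\Delta(R)-S)_++\tfrac12\Delta(u\mid\Pi)+5.$$
Substituting into (10) gives
$$\Delta(v'\mid v,\Pi)\le\tfrac12(G_i+8S\lambda_i)+\tfrac12\big(G_i+\Delta(u\mid\Pi)\big)+4(\Delta(R)-S)_++O(q\log d).$$
Now apply (9) and (8). ∎

## 5. Pointer chasing with rotations

Alice holds $A$ and Bob holds $B$, independent and Haar distributed on $SO(d)$. Put $R_j=A$ for odd $j$ and $R_j=B$ for even $j$. Let $w_0=e_1$ and $w_j=R_jw_{j-1}$.

**Theorem 6.** Let $1\le j\le L$. Consider a deterministic protocol with at most $s$ bits, and put $S=s+Ld\log d$. Suppose that it uses fewer than $j$ messages, or that $s\le jd/1024$. If the party not holding $R_j$ outputs a vector $\zeta$ with $|\zeta|\le1$, then
$$\mathbb E\langle\zeta,w_j\rangle^2\le C\Big(0.9^{\,j}+\frac{LS\log^2d}{d^2}\Big).$$

*Proof.* We may assume that $d$ is large, $j\ge4$, and $S\le d^2/(100\log d)$, since otherwise the bound is trivial. In particular $L\le d$.

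Let $v_0=e_1$ and $v_i=\mathcal N(R_iv_{i-1})$, with independent noise at each step. Divide the transcript into phases. In the first case of the theorem, a phase is one message. In the second, it is a block of $\lfloor d/64\rfloor$ bits. Phases after termination are empty. Let $\Pi_t$ consist of the first $t$ phases, and define, for $1\le i\le L$,
$$K_t(i)=\Delta(v_i\mid\Pi_t,v_1,\dots,v_{i-1}).$$

We need two facts about $O=(\Pi_t,v_1,\dots,v_{i-1})$.

*Independence.* The inputs producing a given transcript form a rectangle, and each transition density of the chain involves only one of $A,B$. So $A$ and $B$ are independent given $O$. Since $v_i$ is generated from $R_i$, $v_{i-1}$ and fresh noise, $v_i$ is independent of $R_{i+1}$ given $O$.

*Bounded information.* By (N2), the density of $O$ given $(A,B)$, relative to the product of uniform measures, is at most $2^sd^{dL}\le e^S$. Let $p$ be the unconditional density of $O$. The posterior density of each matrix is then at most $e^S/p(O)$. By (4), the expected positive part of its relative entropy minus $S$ is at most $1$.

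Apply Lemma 5 conditionally on $O$, with $R=R_{i+1}$ and $v=v_i$, and average. Put $\mathcal E=C(S/d)\log^2d$. Taking $\Pi$ constant gives
$$K_t(i+1)\le K_t(i)+\mathcal E.\tag{11}$$
Since $v_1$ is uniform, $K_0(1)=0$. Hence $K_0(i)\le i\mathcal E$.

*Few messages.* If message $t$ is sent by the holder of $R_{i+1}$, independence gives $K_t(i)=K_{t-1}(i)$. Otherwise it gives $K_t(i+1)=K_{t-1}(i+1)$. In both cases (11) yields
$$K_t(i+1)\le K_{t-1}(i)+\mathcal E.$$
Thus $K_t(j)\le j\mathcal E$ whenever $t<j$.

*Few bits.* Condition on $(\Pi_{t-1},v_1,\dots,v_{i-1})$ and let $\Pi$ be phase $t$. The independence fact at times $t-1$ and $t$ supplies both independence hypotheses of Lemma 5. Hence
$$K_t(i+1)\le\tfrac12K_{t-1}(i)+\tfrac12K_t(i)+\mathcal E.$$
Also $K_t(1)=I(v_1;\Pi_t)\le td/64$. Induction on $i$ gives
$$K_t(i)\le d\,2^t(3/4)^{i-1}+i\mathcal E.$$
The protocol ends by phase $t=\lfloor j/4\rfloor$, and $2^{1/4}\cdot\frac34<0.9$.

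In both cases, therefore, $K_t(j)\le2d\cdot0.9^{\,j}+L\mathcal E$ at the end of the protocol. By (N1), $\mathbb E[v_j\mid A,B]=\rho^jw_j$ with $\rho^j\ge1/2$. Given $(\Pi_t,v_1,\dots,v_{j-1})$, the output $\zeta$ is a function of $R_{j+1}$, so it is independent of $v_j$. Jensen's inequality and (3) give
$$\mathbb E\langle\zeta,w_j\rangle^2\le4\,\mathbb E\langle\zeta,v_j\rangle^2\le16\,(K_t(j)+1)/d.\qquad∎$$

## 6. The direction of the solution is hard to find

Let $N=2d$, let $k\ge2$ be an integer, and put $\gamma=1-1/k$. Define
$$W=\begin{pmatrix}0&B\\A&0\end{pmatrix},\qquad M=I-\gamma W,\qquad b=\binom{e_1}0,\qquad z^*=M^{-1}b=\sum_{j\ge0}\gamma^jW^jb.$$
Bob knows the first $d$ rows of $M$, and Alice knows the last $d$. Since $W$ is orthogonal, $\|M\|\le2$ and $\|M^{-1}\|\le k$. The vector $W^jb$ equals $(w_j,0)$ for even $j$ and $(0,w_j)$ for odd $j$.

**Lemma 7.** For every $l\ge1$, $\ \mathbb E\langle b,W^lb\rangle^2\le l/d$.

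*Proof.* The inner product vanishes for odd $l$, and the claim is trivial for $l>d$. So let $l=2m\le d$. The matrix $U=BA$ is Haar distributed.

Put $V_i=\operatorname{span}(e_1,\dots,U^{i-1}e_1)$, with $V_0=\{0\}$. Let $p_i$ be the squared length of the projection of $U^ie_1$ onto $V_i$. For $1\le i\le m$, write $U^{i-1}e_1=x+x'$ with $x\in V_{i-1}$ and $x'\perp V_{i-1}$.

The vector $Ux$ lies in $UV_{i-1}\subset V_i$ and has squared length $p_{i-1}$. Conditionally on $Ue_1,\dots,U^{i-1}e_1$, the vector $Ux'$ is uniform on a sphere of radius at most $1$ in $(UV_{i-1})^\perp$. That space has dimension at least $d/2$, and $UV_{i-1}$ has codimension at most one in $V_i$. Therefore $\mathbb Ep_i\le\mathbb Ep_{i-1}+2/d$.

Finally, $\langle b,W^lb\rangle^2=\langle e_1,U^me_1\rangle^2\le p_m$. ∎

**Proposition 8.** There are absolute constants $k_0,c_0>0$ such that the following holds. Let $k\ge k_0$ and $h\ge1$ be integers, put $L=(h+2)k$, and assume
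$$s_*:=\frac{c_0\,16^{-h}d^2}{L^2\log^2d}\ \ge\ Ld\log d.\tag{12}$$

1. The event $\mathcal G=\{k/4\le|z^*|^2\le2k\}$ has probability at least $0.99$.
2. Suppose a protocol outputs a unit vector $\zeta$ within distance $4^{-h-5}$ of $z^*/|z^*|$, with probability at least $0.6$ over $A$, $B$ and its coins. Then it sends more than $hkd/1024$ bits. If it sends at most $s_*$ bits, it uses more than $hk$ messages.

*Proof.* By (12), $L^3/d\le c_016^{-h}$. For $0\le j\le L$, write
$$\langle z^*,W^jb\rangle=\gamma^j+X_j,\qquad X_j=\sum_{i\ge0,\ i\ne j}\gamma^i\langle b,W^{|i-j|}b\rangle.$$
Lemma 7, Minkowski's inequality and Cauchy–Schwarz give
$$(\mathbb EX_j^2)^{1/2}\le\sum_{i\ge0}\gamma^i\sqrt{(i+L)/d}\le\sqrt{2L^3/d}\le\sqrt{2c_0}\;4^{-h}.\tag{13}$$
Expanding the square gives $|z^*|^2=(1+2X_0)/(1-\gamma^2)$, and $k/2\le1/(1-\gamma^2)\le k$. Part 1 follows from (13) and Markov's inequality when $c_0$ is small.

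Suppose part 2 fails, and fix the coins so that the success probability is still at least $0.6$. In either case of failure, Theorem 6 applies to every $j\in(hk,L]$, with $S\le2s_*$.

Let $J$ be the set of the $k$ even integers in $(hk,L]$ if Alice outputs, and of the $k$ odd ones if Bob does. Put $\psi=\frac1k\sum_{j\in J}W^jb$. By convexity and Theorem 6,
$$\mathbb E\langle\zeta,\psi\rangle^2\le C\big(0.9^{\,hk}+2c_016^{-h}/k\big).\tag{14}$$

For a lower bound, put $\theta=4^{-h-2}$, so that $\theta\le\gamma^L$. By (13), for small $c_0$ we have $\langle z^*,\psi\rangle\ge\theta/2$ with probability at least $0.99$. By Lemma 7,
$$\mathbb E|\psi|^2\le1/k+\sqrt{2k/d}\le2/k,$$
so $|\psi|\le10/\sqrt k$ with probability at least $0.98$.

With probability at least $1/2$, these two events, the event $\mathcal G$, and the success of the protocol all occur. In that case
$$\langle\zeta,\psi\rangle\ge\frac{\theta}{2\sqrt{2k}}-\frac\theta{64}\cdot\frac{10}{\sqrt k}\ge\frac\theta{6\sqrt k}.$$
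Hence $\mathbb E\langle\zeta,\psi\rangle^2\ge16^{-h-2}/(72k)$. For $k_0$ large and $c_0$ small, this contradicts (14) for every $h\ge1$. ∎

## 7. Gap amplification and the main theorems

The system $Mz=b$ itself is easy at constant residual. Indeed, $z=\sum_{j<m}(1-j/m)\gamma^jW^jb$ has residual $\frac1m|\sum_{j=1}^m\gamma^jW^jb|$, which is typically $O(m^{-1/2})$. We therefore amplify the gap as in [BV21], keeping track of the condition number.

**Lemma 9.** For $\mu\ge1$, let $M_\mu=\big(bb^\top+\mu(I-bb^\top)\big)M$.

1. If $|M_\mu z-b|\le\varepsilon<1$, then some $\alpha>0$ satisfies $|M(z/\alpha)-b|\le\dfrac{\varepsilon}{\mu\sqrt{1-\varepsilon^2}}$.
2. $\|M_\mu\|\le2\mu$ and $\|M_\mu^{-1}\|\le|z^*|+k/\mu$.

*Proof.* Write $Mz=\alpha b+e$ with $e\perp b$. Then $(1-\alpha)^2+\mu^2|e|^2\le\varepsilon^2$. So $\alpha>0$, and
$$\mu^2|e|^2\le\varepsilon^2-(1-\alpha)^2=\frac{\alpha^2\varepsilon^2-(\alpha-1+\varepsilon^2)^2}{1-\varepsilon^2}\le\frac{\alpha^2\varepsilon^2}{1-\varepsilon^2}.$$
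This proves part 1. Part 2 follows from $\|M\|\le 2$ and $M_\mu^{-1}=z^*b^\top+\mu^{-1}M^{-1}(I-bb^\top)$. ∎

The matrix $M_\mu$ is $M$ with every row but the first multiplied by $\mu$. The parties can form it without communication.

**Proof of Theorem 1.** Put $\omega=\sqrt{1-\varepsilon^2}/\varepsilon$, so that $\tau=\sqrt\kappa\,\operatorname{arcsinh}\omega$. Choose
$$h=\max\{1,\lfloor\log_4\omega\rfloor-6\},\quad a=\max\{1,4^7/\omega\},\quad k=\Big\lfloor\frac{\sqrt\kappa}{5a}\Big\rfloor,\quad\mu=a\sqrt k.$$
If $\omega\ge4^7$, then $k\asymp\sqrt\kappa$ and $h\asymp\operatorname{arcsinh}\omega$. Otherwise $h=1$ and $k\asymp\omega\sqrt\kappa\asymp\tau$. In both cases, for large $C_0$,
$$k\ge k_0,\qquad hk\asymp L\asymp\tau,\qquad4^{-h}\asymp\varepsilon,\qquad a\omega\ge4^{h+6}.$$
Thus $s_*\asymp\varepsilon^2N^2/(\tau^2\log^2N)$, and (1) implies (12) when $c$ is small.

Multiply $M_\mu$ by the public scalar $\sqrt{2k}+k/\mu$. On $\mathcal G$, Lemma 9 shows that the resulting singular values lie between $1$ and
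$$2\mu\sqrt{2k}+2k\le5ak\le\sqrt\kappa.$$
So on $\mathcal G$ this is a valid instance of LS$(N,\kappa,\varepsilon)$.

Run the given protocol and undo the scalar. With probability at least $0.99\cdot\frac23>0.6$, the event $\mathcal G$ holds and we obtain $z$ with $|M_\mu z-b|\le\varepsilon$. Lemma 9 then gives
$$|z/\alpha-z^*|\le\frac k{\mu\omega}=\frac{\sqrt k}{a\omega}\le2\cdot4^{-h-6}\,|z^*|.$$
Normalization at most doubles relative error. So $z/|z|$ is within $4^{-h-5}$ of $z^*/|z^*|$, and computing it does not require knowing $\alpha$. Proposition 8 gives (a) and (b). ∎

**Proof of Theorem 2.** In each setting below, $L\asymp\tau$ and $4^{-h}\asymp\varepsilon$, so (1) implies (12).

*Setting 1.* Take $k=\lfloor\sqrt\kappa/2\rfloor$ and $h=\lfloor\log_4(1/\varepsilon)\rfloor-6$. For $z=(x,y)$, define
$$f_A(z)=k^2\Big(\tfrac{1+\gamma^2}2|z|^2-2\gamma\langle y,Ax\rangle\Big),\qquad f_B(z)=k^2|Mz-b|^2-f_A(z).$$
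Since
$$|Mz|^2=(1+\gamma^2)|z|^2-2\gamma\langle y,Ax\rangle-2\gamma\langle x,By\rangle,$$
and $\langle Mz,b\rangle$ does not involve $A$, the function $f_B$ depends only on $B$. Both Hessians have eigenvalues $k^2(1\pm\gamma)^2\in[1,\kappa]$, and the sum is minimized at $z^*$. Relative error $\varepsilon$ gives direction error at most $2\varepsilon\le4^{-h-5}$. Apply Proposition 8.

*Settings 2 and 3.* Take $h=1$ and consider $Mz=b/\sqrt{2k}$. On $\mathcal G$, its solution lies in the unit ball and has norm at least $8^{-1/2}$. A residual of at most $4^{-8}/k$ therefore gives direction error at most $4^{-6}$.

Let $r_A(z)$ and $r_B(z)$ be the norms of the two parties' blocks of the residual. The functions $r_A^2/8$ and $r_B^2/8$ are convex and 1-smooth. The functions $r_A/2$ and $r_B/2$ are convex and 1-Lipschitz. Additive error $\eta$ gives residual at most $\sqrt{8\eta}$ in the first case and $2\eta$ in the second. Take $k=\lfloor4^{-9}\tau\rfloor$ and apply Proposition 8. ∎

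**Proof of Corollary 3.**

*Part 1.* Apply Theorem 1(a) with $\varepsilon=1/2$ and $\tau\asymp N^{1/3}/\log N$. The solution lies in $[-1,1]^N$. On that cube, the two squared residual norms and their gradients are polynomially bounded. Rescale the domain and the functions.

*Part 2.* Choose $\kappa\asymp N^{a+2/3}/\log^2N$, so that again $\tau\asymp N^{1/3}/\log N$, and apply Theorem 1(a).

*Part 3.* A $p$-pass algorithm gives a protocol with at most $2p$ messages and $2ps$ bits. Decrease $\kappa$ until $\tau$ is a small constant times the stated minimum. If $\kappa$ or $\tau$ falls below $C_0$, there is nothing to prove. Otherwise (1) holds because $s\ge N\log N$. If $2p<c\tau$, then $2ps$ is below the threshold in Theorem 1(b), a contradiction. ∎

**Finite precision.** For $\kappa\le N^{O(1)}$, Theorem 1 holds, with different constants, for entries of $O(\log N)$ bits. Start from a real instance with parameters $\kappa/16$ and $\varepsilon'=\min\{2\varepsilon,(1+\varepsilon)/2\}$, which changes $\tau$ by a constant factor. Double the matrix and round it. An $\varepsilon$-solution of the rounded system has norm at most $2$, and $\varepsilon'-\varepsilon\ge N^{-O(1)}$ by (1). So it yields an $\varepsilon'$-solution of the real system.
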